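\documentclass[11pt]{article}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\PBr}{\operatorname{PBr}}
\newcommand{\dev}{\operatorname{dev}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\D}{\mathbb D}
\newcommand{\wD}{\widetilde{\mathbb D}}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cP}{\mathcal P}

\begin{document}
\title{Six-cycles and short loops in spherical Deligne complexes\\ of types $D_n$ and $A_n$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
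Let $\Delta$ be the Artin complex of type $D_n$. For every $n\ge 3$ we prove that each zigzag 6-cycle in $\Delta$ has a quasi-center. More generally, finitely many vertices that are pairwise bounded below have a common lower bound. This settles a conjecture of Haettel, which Huang had verified for $n=3,4$.

We also prove the Charney--Davis conjecture for braid groups: the spherical Deligne complex of type $A_n$, with its Moussong metric, is CAT$(1)$ for every $n$.
\end{abstract}

\section{Introduction}

\subsection{Background and motivation}
Let $A_S$ be an Artin group, and for $s\in S$ let $A_{\hat s}$ be the subgroup generated by $S\setminus\{s\}$. The \emph{Artin complex} has a vertex of \emph{type} $\hat s$ for each coset $gA_{\hat s}$, and its simplices are the families of cosets that share an element. If the Coxeter group is finite, it is also known as the \emph{spherical Deligne complex}. Giving each top simplex the shape of a chamber of the round Coxeter sphere then defines its \emph{Moussong metric}.

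Charney and Davis \cite{CD} conjectured that this metric is always CAT$(1)$, and showed that this would imply the $K(\pi,1)$-conjecture. Their conjecture was proved in type $A_3$ by Charney \cite{Cha} and in type $B_3$ by Goldman and Herron \cite{GHe}. For braid groups on more than four strands it is listed as open in \cite{HH}. Panov and Petrunin \cite{PP26} recently proved a consequence of its complex analogue, which is due to Allcock \cite{All13}.

A combinatorial substitute for the CAT$(1)$ condition asks that certain 4-cycles and 6-cycles have simple fillings. In types $A_n$ and $B_n$ such statements are due to Crisp--McCammond and Haettel, see \cite{Hae}, and Haettel conjectured an analogue in type $D_n$. Huang \cite{Hua} filled one family of 6-cycles for all $n$, and proved the whole conjecture for $n=3,4$. That is still the range recorded in \cite{GH25}.

A proof of the $K(\pi,1)$-conjecture has now been announced \cite{OAI}. The curvature questions go beyond asphericity, and conditions on 6-cycles are hypotheses of the geometric theorems of \cite{HH,GH26}. A further article verifying such conditions for many groups is announced in \cite{GH26}. We have not seen it, and it may overlap with Theorem~\ref{thm:A}.

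\subsection{Main results}
Let $\Lambda$ be the diagram of type $D_n$ with $n\ge3$. Its vertices $\delta_3,\dots,\delta_n$ form a path, and $\delta_1,\delta_2$ are joined to $\delta_3$. Let $\Delta_\Lambda$ be the Artin complex. Let $\cP$ consist of the vertices of $\Delta_\Lambda$ and the midpoints of the edges joining types $\hat\delta_1$ and $\hat\delta_2$. Vertices of these two types have \emph{level} $1$, the midpoints have level $2$, and vertices of type $\hat\delta_k$ have level $k$ for $k\ge 3$. Write $x<y$ if $x$ and $y$ lie in a common simplex and $x$ has smaller level.

\begin{thm}\label{thm:A}
Let $n\ge 3$. If finitely many elements of $\cP$ pairwise have a lower bound, then they have a common lower bound of level $1$.
\end{thm}

For three elements this is Haettel's conjecture \cite[Conjecture 7.5]{Hua}. A 6-cycle $x_1y_1x_2y_2x_3y_3$ in $\Delta_\Lambda$ is \emph{zigzag} if $x_i<y_i>x_{i+1}$ for all $i\in\mathbb Z/3\mathbb Z$. Applying the theorem to $y_1,y_2,y_3$ proves \cite[Conjecture 7.2]{Hua}:

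\begin{cor}\label{cor:A}
For every $n\ge3$, each zigzag 6-cycle in $\Delta_\Lambda$ has a quasi-center. More precisely, some vertex of type $\hat\delta_1$ or $\hat\delta_2$ is adjacent to $y_1$, $y_2$ and $y_3$.
\end{cor}

The link of a vertex of level $1$ is the Artin complex of the braid group on $n$ strands. Our second result determines the curvature of these links. It extends Charney's theorem, which is the case $D_3=A_3$ of \cite[Corollary 1.3]{Hua}, to any number of strands.

\begin{thm}[a special case of Theorem~\ref{thm:mass}]\label{thm:B}
For every $n$, the spherical Deligne complex of type $A_n$ with its Moussong metric is CAT$(1)$.
\end{thm}

We do not prove that $\Delta_\Lambda$ itself is CAT$(1)$ when $n\ge4$; see Section~\ref{sec:end}.

\subsection{Discussion of proofs}
The two proofs are independent. For Theorem~\ref{thm:A}, we use the semi-direct product decomposition of \cite{CP}, in the orbifold form of \cite{All02}. It turns the vertices of level $1$ into boundary points of the universal cover of a disk with cone points. Every other element of $\cP$ becomes a convex region, bounded by lifts of a simple arc. Such arcs are the cut curves of Crisp and McCammond. We lift their tangent directions to $\R$, as for the graded curves of \cite{KS}. A counterexample would then produce a polygon whose boundary has total turning zero, which is impossible.

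For Theorem~\ref{thm:B}, we deform the metric. By a principle of Bowditch \cite{Bow}, a short loop that cannot be shrunk persists as long as it stays short and the space stays locally CAT$(1)$. We give each strand a mass, so that energy depends linearly on the masses. With five or more strands, there are enough parameters to send one mass to zero while a given loop stays short, and we conclude by induction.

For four strands with arbitrary masses, we instead shrink all the triangles to points. This destroys the local CAT$(1)$ condition on the complex. However, the condition survives in a complexification, which carries a polyhedral version of the metrics of Deligne--Mostow, Thurston and Couwenberg--Heckman--Looijenga \cite{DM,Thu,CHL}. Here we rely on a theorem of Panov and Petrunin \cite{PP16}.

\subsection{Structure of the article}
Section~\ref{sec:prelim} contains background. Theorem~\ref{thm:A} is proved in Section~\ref{sec:D}, and Theorem~\ref{thm:B} in Sections~\ref{sec:bigon}--\ref{sec:five}. Section~\ref{sec:end} describes what remains open.

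\section{Preliminary}\label{sec:prelim}

\subsection{The Artin group of type $D_n$ as a semi-direct product}
Let $U=\langle r_1,\dots,r_n\mid r_i^2=1\rangle$ and $U_k=\langle r_1,\dots,r_k\rangle$. The subgroup $U^+$ of elements of even length is free on $\beta_i=r_1r_{i+1}$, for $1\le i<n$. The generator $\sigma_i$ of the braid group $\Br_n$ acts on $U$ by
\[
r_i\mapsto r_{i+1},\qquad r_{i+1}\mapsto r_{i+1}r_ir_{i+1},\qquad r_j\mapsto r_j\quad (j\ne i,i+1).
\]
In the basis $\beta_i$, the restriction of this action to $U^+$ is the one used in \cite{CP} and \cite[Proposition 3.3]{Hua}. Their result therefore reads as follows.

\begin{prop}[\cite{CP}]
There is an isomorphism $A_\Lambda\to U^+\rtimes\Br_n$ sending $\delta_1$ to $\beta_1\sigma_1$ and $\delta_{i+1}$ to $\sigma_i$ for $1\le i<n$.
\end{prop}

Thus $A_\Lambda$ acts on the set $U$ by $(u,b)\cdot w=u\,b(w)$, with orbits $U^+$ and $U^+r_1$. The stabilizer of $1$ is $\Br_n=A_{\hat\delta_1}$. In $U\rtimes\Br_n$ we have $r_1\sigma_1r_1=\delta_1$, and $r_1$ commutes with the other $\sigma_i$. So the stabilizer of $r_1$ is $r_1\Br_nr_1=A_{\hat\delta_2}$. We may therefore identify the set of vertices of level $1$ with $U$. For $y\in\cP$, put $N(y)=\{w\in U: w\le y\}$.

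\begin{lem}\label{lem:coset}
If $y$ has level $k+1\ge2$ and lies in the top simplex given by $(u,b)\in A_\Lambda$, then $N(y)=u\,b(U_k)$. In particular, $x\le y$ implies $\emptyset\ne N(x)\subset N(y)$.
\end{lem}

\begin{proof}
We may assume that $(u,b)$ is the identity. For $k=1$ we have $N(y)=\{1,r_1\}=U_1$. For $k\ge2$ we have $N(y)=A_{\hat\delta_{k+1}}\cdot\{1,r_1\}$. Each generator of $A_{\hat\delta_{k+1}}$ preserves the set $U_k$, so $N(y)\subset U_k$. Conversely, $\beta_1=\delta_1\delta_2^{-1}$ and $\beta_i=\delta_{i+1}\beta_{i-1}\delta_{i+1}^{-1}$. Hence $A_{\hat\delta_{k+1}}$ contains $\langle\beta_1,\dots,\beta_{k-1}\rangle=U_k\cap U^+$, and $U_k\subset N(y)$.
\end{proof}

\subsection{Turning of plane curves}
The \emph{turning} of a closed, piecewise regular curve in $\C$ without cusps is the total change in the argument of its tangent, where each corner contributes an angle in $(-\pi,\pi)$. By Hopf's Umlaufsatz, a counterclockwise Jordan curve $\Gamma$ has turning $2\pi$. Suppose that $f$ is holomorphic near the closed region bounded by $\Gamma$, and that $f'$ has no zero on $\Gamma$. By the argument principle,
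\begin{equation}\label{eq:turn}
\text{turning of }f\circ\Gamma=2\pi\,(1+\#\{\text{zeros of $f'$ inside }\Gamma\})>0 .
\end{equation}

\subsection{Piecewise Euclidean cones}
By a \emph{cone} we mean a complex $Y$ of Euclidean simplicial cones with a common apex, glued isometrically along faces, and having finitely many shapes. We write $|x|$ for the distance from $x$ to the apex. We use the following facts from \cite[II.3.14, II.5.4, I.7.29]{BH}.
\begin{itemize}
\item $Y$ is CAT$(0)$ if and only if its unit sphere is CAT$(1)$.
\item If $Y$ is locally CAT$(0)$ away from the apex but is not CAT$(0)$, then its unit sphere contains an isometrically embedded circle of length $<2\pi$. This circle consists of finitely many segments, each lying in a simplex.
\end{itemize}
A family of metrics $(q_t)$ on $Y$ is \emph{continuous} if the simplicial cones fall into finitely many classes, on each of which $q_t$ is given by one Gram matrix depending continuously on $t$. The identity map between nearby members is then bi-Lipschitz with constant close to $1$. In particular, a limit of CAT$(0)$ members is CAT$(0)$.

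The next result is the local step in the main theorem of \cite{PP16}.

\begin{thm}[Panov--Petrunin]\label{thm:PP}
Let $N$ be a cone that is PL homeomorphic to $\R^4$. Suppose that all its cone angles are at most $2\pi$, and that the holonomy of its regular part lies in $U(2)$. Then the metric completion of the universal cover of the regular part is CAT$(0)$.
\end{thm}

\section{Six-cycles in the $D_n$ complex}\label{sec:D}
If one of the elements in Theorem~\ref{thm:A} has level $1$, then it is itself a common lower bound. So by Lemma~\ref{lem:coset} it suffices to prove the following.

\begin{thm}\label{thm:helly}
Let $n\ge3$. For $1\le i\le \ell$, let $u_i\in U$, $b_i\in\Br_n$ and $1\le k_i<n$. If the cosets $u_ib_i(U_{k_i})$ pairwise intersect, then they have a common element.
\end{thm}

\subsection{Cosets as convex regions}
Let $\D$ be a closed disk with $n$ cone points of order $2$, and fix $*\in\partial\D$. The orbifold fundamental group of $(\D,*)$ is $U$. The boundary represents $r_1\cdots r_n$, and the action of $\Br_n$ is induced by homeomorphisms that fix $\partial\D$.

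As $n\ge3$, we can give $\D$ a hyperbolic metric with geodesic boundary. Its universal orbifold cover $\wD$ is a convex subset of the Poincar\'e disk. We identify $\D$ conformally with the closed unit disk in $\C$. The covering $f\colon\wD\to\D$ is then holomorphic, and its critical points lie over the cone points. We call the points of $f^{-1}(*)$ \emph{base points}, and identify them with the elements of $U$.

Choose closed intervals $I_1\subset\dots\subset I_\ell$ in $\partial\D$, with $*$ in their interiors and with no two sharing an endpoint.

\begin{lem}\label{lem:region}
For each $i$ there is a simple geodesic arc $c_i$ that misses the cone points and meets $\partial\D$, transversally, exactly in the endpoints of $I_i$, with the following property. Let $\D_i$ be the closed disk bounded by $I_i\cup c_i$. Then $u_ib_i(U_{k_i})$ is the set of base points in some component $P_i$ of $f^{-1}(\D_i)$. Moreover $P_i$ is convex.
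\end{lem}

\begin{proof}
Join the endpoints of $I_i$ by a standard simple arc around the first $k_i$ cone points, and apply a homeomorphism representing $b_i$. The resulting arc $c$ cuts off a disk with orbifold fundamental group $b_i(U_{k_i})$. So two base points lie in the same left coset of this group exactly when no lift of $c$ separates them.

The element $b_i(r_1\cdots r_{k_i})$ is not a power of $r_1\cdots r_n$, as one sees in the abelianization of $U$. Hence each lift of $c$ joins two different components of $\partial\wD$. Replace each lift by the geodesic with the same endpoints. Distinct lifts are disjoint, so their endpoints are unlinked and the geodesics are disjoint too. The two ends of a lift lie over different points of $\partial\D$, so no nontrivial element of $U$ preserves one of these geodesics. By disjointness, none of them passes through a fixed point of such an element. They therefore project to a simple arc $c_i$ missing the cone points.

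Whether a lift separates two base points depends only on its endpoints. This gives the statement about cosets. Finally $P_i$ is an intersection of $\wD$ with half-planes.
\end{proof}

We call the lifts of $c_i$ that bound $P_i$ its \emph{chords}. Chords of $P_i$ and $P_j$, for $i\neq j$, have no common endpoint. So they meet at most once, and transversally.

Orient $\partial\D$ counterclockwise, and orient $c_i$ so that $\D_i$ is on its left. Thus $c_i$ starts at the terminal point of $I_i$. Fix a real value for the argument of the tangent to $\partial\D$ at $*$. Continue this value forward along $I_i$, through the left turn onto $c_i$, and then along $c_i$. This defines a continuous function $\tau_i\colon c_i\to\R$ lifting the tangent direction.

From now on assume that the cosets pairwise intersect, so that each $P_i\cap P_j$ contains a base point.

\begin{lem}\label{lem:angle}
If $p\in c_i\cap c_j$ lies in $f(P_i\cap P_j)$, then $|\tau_i(p)-\tau_j(p)|<\pi$.
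\end{lem}

\begin{proof}
Join a base point in $P_i\cap P_j$ to a lift of $p$ in $P_i\cap P_j$ by a geodesic. By convexity, it meets the chords of $P_i$ and $P_j$ only at its end. So $p$ can be reached from $*$ in the complement of $c_i\cup c_j$. Hence there is a smooth \emph{simple} arc $\eta$ from $p$ to $*$ whose interior lies in the interiors of both $\D_i$ and $\D_j$. We take it transverse to $c_i$ and $c_j$ at $p$, and to $\partial\D$ at $*$.

Travel from $*$ along $I_i$, then along $c_i$ as far as $p$, and return along $\eta$. This is a counterclockwise Jordan curve. At $p$ it turns left, by an angle $\alpha_i\in(0,\pi)$. By the Umlaufsatz, $\tau_i(p)+\alpha_i$ is determined by $\eta$ and by the value fixed at $*$. The same holds for $j$. So $\tau_i(p)+\alpha_i=\tau_j(p)+\alpha_j$, and the lemma follows.
\end{proof}

\begin{cor}\label{cor:zero}
Let $\Gamma$ be a closed curve made of subarcs of the $c_i$, each traversed positively. Suppose that each corner where $\Gamma$ passes from $c_i$ to $c_j$ lies in $f(P_i\cap P_j)$. Then $\Gamma$ has turning $0$.
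\end{cor}

\begin{proof}
At such a corner $p$, the exterior angle and $\tau_j(p)-\tau_i(p)$ are congruent modulo $2\pi$, and both lie in $(-\pi,\pi)$. So they are equal, and the turning is a telescoping sum.
\end{proof}

\subsection{Finding a common base point}

\begin{lem}\label{lem:triple}
Any three of the regions $P_i$ have a common point.
\end{lem}

\begin{proof}
Suppose that $P_1\cap P_2\cap P_3=\emptyset$, and take $z\in P_1\cap P_2$. Some chord $e_3$ of $P_3$ separates $z$ from $P_3$. Both $P_1$ and $P_2$ meet $P_3$, so they meet $e_3$, in two disjoint closed intervals. Let $a\in P_1$ and $b\in P_2$ be the ends of the gap between these intervals. Then $a$ lies on a chord $e_1$ of $P_1$ that separates $b$ from $P_1$. Likewise $b$ lies on a chord $e_2$ of $P_2$ that separates $a$ from $P_2$.

In the triangle $zab$, the chord $e_1$ runs from $a$ to the side $zb$, and $e_2$ runs from $b$ to the side $za$. So they cross at a point $w$ of this triangle, and $w\notin e_3$. The triangle $abw$ has its sides on $e_1,e_2,e_3$, and it lies on the side of each $e_i$ opposite to $P_i$. Thus, going clockwise around $abw$, we traverse each chord positively. Each vertex lies on two of the chords, hence in the two corresponding regions. By Corollary~\ref{cor:zero}, the image of the boundary of $abw$ under $f$ has turning $0$. This contradicts \eqref{eq:turn}.
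\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:helly}]
By Lemma~\ref{lem:triple} and Helly's theorem, applied in the Klein model, the convex set $R=\bigcap_iP_i$ is nonempty. It is a component of the preimage of $\bigcap_i\D_i$, so $f(R)$ is a component of $\bigcap_i\D_i$.

Suppose that $R$ misses $\partial\wD$. By Lemma~\ref{lem:angle}, the directions of the arcs $c_i$ through any point of $f(R)$ lie within an angle $<\pi$. So near each of its boundary points, $f(R)$ is a half-disk or a sector with positive angle. Hence $f(R)$ is a compact connected planar surface with corners. Its outer boundary, traversed counterclockwise, is a Jordan curve satisfying the hypothesis of Corollary~\ref{cor:zero}. This contradicts the Umlaufsatz.

So $R$ contains a point $p\in\partial\wD$. Each $P_i$ contains the whole lift of $I_i$ through $p$. These lifts contain the same base point, which therefore lies in all the cosets.
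\end{proof}

\section{Short bigons in a family of cones}\label{sec:bigon}
This section gives a version of results of Bowditch \cite{Bow}. We include a proof because our spaces are not locally compact.

\begin{definition}
A path from $x$ to $y$ in a cone is \emph{$\epsilon$-short} if its length is at most $|x|+|y|-\epsilon$. It is \emph{short} if this holds for some $\epsilon>0$. A \emph{bigon} is a pair of short paths with the same endpoints. It is \emph{trivial} if, for some $\epsilon>0$, the two paths are homotopic rel endpoints through $\epsilon$-short paths. Otherwise it is \emph{essential}.
\end{definition}

\begin{lem}\label{lem:bigon}
Let $(q_t)$ be a continuous family of metrics on a cone $Y$, each of them locally CAT$(0)$ away from the apex.
\begin{enumerate}
\item A bigon formed by two geodesics with different images is essential.
\item The two paths of a trivial bigon are homotopic rel endpoints through paths no longer than the longer of the two.
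\item Let $(t_s,\alpha_s,\beta_s)$ depend continuously on $s\in[0,1]$, where $(\alpha_s,\beta_s)$ is a bigon of $\epsilon$-short paths for $q_{t_s}$. The endpoints may move. Then these bigons are all trivial or all essential.
\end{enumerate}
\end{lem}

\begin{proof}
Every point $p$ of an $\epsilon$-short path satisfies $|p|\ge\epsilon/2$. So one of the linear coordinates of $p$, in a simplicial cone containing it, is bounded below. These coordinates are Lipschitz on $Y$, so a ball of definite radius about $p$ lies in the open star of a ray. That star is an open subset of the tangent cone along the ray, which is CAT$(0)$. Hence there is $\rho>0$, depending on $\epsilon$ and locally uniform in $t$, such that all the balls $B(p,10\rho)$ are convex and CAT$(0)$.

A \emph{polygon} is a broken geodesic $p_0=x,p_1,\dots,p_N=y$ with sides $\ell_i=d(p_{i-1},p_i)\le\rho$. An $\epsilon$-short path can be deformed to any fine enough inscribed polygon without increasing its length. Two $\epsilon$-short polygons with $d(p_i,p_i')\le\rho$ for all $i$ are joined by moving the vertices along geodesics. By convexity of the metric, the length never exceeds the larger of the two lengths. In particular, two $\epsilon$-short paths with the same endpoints and uniform distance at most $\rho$ form a trivial bigon.

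Let $\mathsf M$ be the operation that simultaneously replaces each interior vertex $p_i$ by the midpoint of $p_{i-1}$ and $p_{i+1}$. It moves vertices by at most $\rho$. The new $i$-th side is at most $(\ell_{i-1}+\ell_{i+1})/2$, where $\ell_0=\ell_1$ and $\ell_{N+1}=\ell_N$. So $\mathsf M$ increases neither the longest side nor the length. For two polygons with $d_i=d(p_i,p_i')\le\rho$, the new distances are at most $(d_{i-1}+d_{i+1})/2$, while $d_0=d_N=0$. So the distances tend to $0$ under iteration of $\mathsf M$.

Now take a homotopy from $\alpha$ to $\beta$ through $\epsilon$-short paths. A fine grid gives a finite chain of inscribed polygons, from $p$ in $\alpha$ to $p'$ in $\beta$, in which consecutive polygons are $\rho$-close. Hence the distance between $\mathsf M^kp$ and $\mathsf M^kp'$ tends to $0$. For large $k$, the sequence $\alpha,p,\mathsf Mp,\dots,\mathsf M^kp,\mathsf M^kp',\dots,p',\beta$ proves (2). If $\alpha$ and $\beta$ are geodesics, then $\mathsf M^kp$ and $\mathsf M^kp'$ stay inscribed in them, so their images coincide. This proves (1).

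For (3), suppose the bigon at $s$ is trivial. By (2), the homotopy can be chosen through $\epsilon$-short paths. Extend all these paths by geodesics to the endpoints of the bigon at $s'$. If $|s-s'|$ is below a bound independent of $s$, the extended paths are $\epsilon/2$-short for $q_{t_{s'}}$. After reparametrization, the first and last of them are also as close as we like to $\alpha_{s'}$ and $\beta_{s'}$. So the bigon at $s'$ is trivial, and (3) follows.
\end{proof}

\section{Braids on at most four strands}\label{sec:four}

\subsection{Masses}
From now on $\Delta$ is the Artin complex of $\Br_n$, and $X=X_n$ is the cone over it. The maximal cones, or \emph{chambers}, of $X$ are indexed by $\Br_n$. The quotient of $X$ by the pure braid group $\PBr_n$ is $V=\R^n/\R(1,\dots,1)$, divided into its Weyl chambers. We regard the coordinates as the positions of $n$ particles on a line. A chamber orders the particles, and a vertex $v$ of $\Delta$ splits them into a left set $J(v)$ and its complement.

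Given masses $m_1,\dots,m_n>0$, pull back to $X$ the quadratic form
\[
q_m(x)=\min_{c\in\R}\sum_i m_i(x_i-c)^2 .
\]
For equal masses, the unit sphere is $\Delta$ with its Moussong metric. So Theorem~\ref{thm:B} follows from the next statement.

\begin{thm}\label{thm:mass}
For all $n$ and all positive masses, $(X_n,q_m)$ is CAT$(0)$.
\end{thm}

For $n\le 2$ the space is a point or a tree. This section treats $n=3,4$.

\subsection{Shrinking the simplices}
Normalize $\sum m_i=1$, and put $m(v)=\sum_{i\in J(v)}m_i$. We also write $v$ for the point on the ray of $v$ that lies over the indicator function of the complement of $J(v)$. For $0\le\theta<\pi$, define a symmetric kernel on $[0,1]$ by
\[
G_\theta(s,s')=\frac{\sin(\theta s)\,\sin(\theta(1-s'))}{\theta\sin\theta}\qquad(s\le s').
\]
Here and below, formulas at $\theta=0$ are read as limits. This kernel is the Dirichlet Green's function of $-d^2/ds^2-\theta^2$. So it is the reproducing kernel for the inner product $\int(\phi'\psi'-\theta^2\phi\psi)$ on functions vanishing at $0$ and $1$, and the resolvent identity gives
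\begin{equation}\label{eq:res}
\partial_\theta G_\theta(s',s'')=2\theta\int_0^1G_\theta(s',s)\,G_\theta(s,s'')\,ds .
\end{equation}
Define a metric $q^\theta$ on $X$ by $q^\theta(v,v')=G_\theta(m(v),m(v'))$ for vertices $v,v'$ of a common chamber. Then $q^0=q_m$. Let $x\mapsto\phi_x$ be the map that is linear on chambers and has $\phi_v=G_\theta(\cdot,m(v))$. It is isometric on each chamber, and $\phi_x\ge0$.

Let $s_-<s<s_+$, and put $\mu=\theta(s-s_-)$ and $\nu=\theta(s_+-s)$. Then
\begin{equation}\label{eq:proj}
G_\theta(\cdot,s)=\frac{\sin\nu\;G_\theta(\cdot,s_-)+\sin\mu\;G_\theta(\cdot,s_+)}{\sin(\mu+\nu)}+H,
\end{equation}
where $H\ge0$ is the Green's function of $[s_-,s_+]$ with pole at $s$, extended by zero. The function $H$ is orthogonal to $G_\theta(\cdot,s')$ whenever $s'\notin(s_-,s_+)$. Its squared norm is $\sin\mu\sin\nu/(\theta\sin(\mu+\nu))$, which is symmetric in $\mu$ and $\nu$.

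\subsection{A complexification}

\begin{prop}\label{prop:Y}
Let $n=3$ or $4$. There is a cone $Y$ containing $X$ as a subcomplex, and a continuous family of metrics on $Y$ extending $q^\theta$ for $0\le\theta<\pi$, such that:
\begin{enumerate}
\item for $\theta=0$ there is a $1$-Lipschitz retraction $Y\to X$;
\item for each $\theta$, the cone $Y$ is CAT$(0)$ if $n=3$, and is locally CAT$(0)$ away from the apex if $n=4$.
\end{enumerate}
\end{prop}

\begin{proof}
\underline{Step 1: the complex $Y$.}
Remove the hyperplanes $z_a=z_b$ from $V_\C=V+iV$, and let $Y$ be the completion of the universal cover of what remains. The simplicial cones $C+iC'$, for Weyl chambers $C$ and $C'$, lift to the top cells of $Y$. The local fundamental groups are products of pure braid groups, and they inject into $\PBr_n$. Consequently $Y$ is locally the completed universal cover of a small ball minus the hyperplanes, and the preimage of $V$ in $Y$ is $X$ (compare \cite{All13}).

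The homotopy $x+isy$, $0\le s\le1$, lifts to $Y$ and gives a retraction $\re\colon Y\to X$. Rotation by $e^{i\psi}$ lifts to a flow on $Y$, and we set $\im p=\re(e^{-i\pi/2}p)$. Let $p$ be a generic point of a cell over $C+iC'$. The path $\re(e^{-i\psi}p)$, $0\le\psi\le\pi/2$, crosses once each wall separating $C$ from $C'$, always by a clockwise half-turn. We call such crossings positive. So $\re$ and $\im$ map this cell linearly onto chambers $g$ and $gw$, where $w$ is a positive permutation braid.

\smallskip\noindent
\underline{Step 2: vectors attached to the vertices of $\Delta$.}
The recursion below is a form of the Gassner representation. Put $\mu_a=\theta m_a$. We attach to each vertex $v$ a vector $\xi_v$ in a Hermitian space $E$ of dimension $n-1$. The vertices of the chamber $1$ receive a basis with Gram matrix $q^\theta$.

Suppose that, in passing from $g$ to $g\sigma_k$, the particle $a$ moves to the right of its neighbor $b$. Let $J$ be the set of particles to the left of both. We index vectors by their left sets, write $Ja$ for $J\cup\{a\}$, and put $\xi_\emptyset=\xi_{\{1,\dots,n\}}=0$. We require
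\begin{equation}\label{eq:exch}
\xi_{Jb}=e^{i\mu_b}\xi_J+e^{i\mu_a}\xi_{Jab}-e^{i(\mu_a+\mu_b)}\xi_{Ja}.
\end{equation}

To see that this is consistent, define $\partial^\pm_c=\xi_{Kc}-e^{\pm i\mu_c}\xi_K$ for a particle $c$ with the set $K$ on its left. Equation \eqref{eq:exch} says that the move multiplies $\partial^-_a$ by $e^{i\mu_b}$. Equivalently, it says that the move multiplies $\partial^+_b$ by $e^{i\mu_a}$. The quantities attached to the other particles do not change. So the two reduced ways of reversing three consecutive particles $a,b,c$ give the same $\partial_a^-$ and the same $\partial_c^+$. These determine the two new vectors. Distant moves commute, so $\xi_v$ is well defined.

Put $\omega=\mu_a+\mu_b$, and let
\[
\pi_a=\frac{\sin\mu_b\,\xi_J+\sin\mu_a\,\xi_{Jab}}{\sin\omega},\qquad
\pi_b=\frac{\sin\mu_a\,\xi_J+\sin\mu_b\,\xi_{Jab}}{\sin\omega}.
\]
Then \eqref{eq:exch} can be rewritten as
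\begin{equation}\label{eq:normal}
\xi_{Jb}-\pi_b=-e^{i\omega}(\xi_{Ja}-\pi_a).
\end{equation}
By \eqref{eq:proj} and induction, the vectors of every chamber have Gram matrix $q^\theta$, and both sides of \eqref{eq:normal} are normal to the common face. It follows that $\xi_{hv}=\rho(h)\xi_v$ for a unitary representation $\rho$ of $\PBr_n$.

Suppose now that an initial block $J$ of particles moves, keeping its order, to the right of all the others. Put $\mu_J=\sum_{a\in J}\mu_a$. Each $\partial_a^-$ with $a\in J$ is multiplied by $e^{i(\theta-\mu_J)}$. A fixed linear combination of them telescopes to $\xi_J$ before the move, and to $-e^{-i\mu_J}\xi_{J^c}$ after it. Hence
\begin{equation}\label{eq:half}
\xi_{J^c}=-e^{i\theta}\xi_J .
\end{equation}

\smallskip\noindent
\underline{Step 3: the metric.}
Extend $\xi$ linearly over the chambers of $X$. Put $\varphi=(\pi-\theta)/2$, and define
\[
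\dev\colon Y\to E,\qquad \dev(p)=\xi(\re p)+e^{i\varphi}\xi(\im p).
\]
We claim that $\dev$ is injective on each cell. Let $L_g$ be the real span of the vectors of the chamber $g$. It is a real form of $E$; let $\kappa_g$ be the corresponding conjugation. By \eqref{eq:normal}, $\kappa_{g\sigma_k}$ is $\kappa_g$ followed by the unitary map that multiplies the normal line of the common face by $e^{2i\omega}$ and fixes its orthogonal complement.

Follow a reduced gallery from $g$ through $gw$ to $gw_0$, where $w_0$ is the half twist, and perform these rotations gradually. We obtain a path of unitary maps from $1$ through $\kappa_{gw}\kappa_g$ to $\kappa_{gw_0}\kappa_g$. Its logarithmic derivative is $i$ times a positive semidefinite operator, so the arguments of its eigenvalues are nondecreasing. The total increase of their sum is $\sum_{a<b}2(\mu_a+\mu_b)=2(n-1)\theta$. By \eqref{eq:half}, $L_{gw_0}=e^{i\theta}L_g$, so the path ends at the scalar $e^{2i\theta}$. As $0\le2\theta<2\pi$, each of the $n-1$ arguments therefore ends exactly at $2\theta$.

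Thus the arguments of the eigenvalues of $\kappa_{gw}\kappa_g$ lie in $[0,2\theta]$. A nonzero vector of $L_g\cap e^{i\varphi}L_{gw}$ would be an eigenvector with eigenvalue $e^{-2i\varphi}=e^{i(\pi+\theta)}$, which is impossible. This proves the claim.

Pull back the norm of $E$ to each cell. This defines a continuous family of $\PBr_n$-invariant metrics on $Y$ that extend $q^\theta$. They descend to $V_\C$. For $\theta=0$, the map $\dev$ is the projection to $V_\C$ with the complexification of $q_m$. This gives (1).

\smallskip\noindent
\underline{Step 4: local structure.}
By Theorem~\ref{thm:PP} and a limiting argument at $\theta=0$, it is enough to show the following for $\theta>0$. Each tangent cone $T$ of $V_\C$, at a point of a stratum of complex codimension $k\le2$, splits as $\C^{n-1-k}\times N$. Here $N$ is PL homeomorphic to $\R^{2k}$, has unitary holonomy, and is singular exactly along the hyperplanes, with angles less than $2\pi$. Indeed, the corresponding tangent cone of $Y$ is then the product of $\C^{n-1-k}$ with the completed universal cover of the regular part of $N$. The latter is a point, a planar cone of infinite angle, or a space as in Theorem~\ref{thm:PP}.

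A stratum $Z$ of $Y$ contains an open face $F$ of $X$, and it is fixed by the local fundamental group at $F$. By \eqref{eq:normal}, the fixed space $E_Z$ of this group in $E$ is the complex span of the vectors of $F$. So $\dev(Z)\subset E_Z$, and $Z$ and $E_Z$ have the same dimension. The map $\dev\colon Z\to E_Z$ is a local homeomorphism at $\theta=0$, and it stays injective on cells as $\theta$ varies. So it preserves the orientation of the top cells of $Z$ and has local degree one. Hence it is a local isometry for every $\theta$. Applied to the open stratum, this shows that $V_\C$ is flat off the hyperplanes, with holonomy $\rho$.

The cone angle at a codimension two cell in $\{z_a=z_b\}$ is determined modulo $2\pi$ by the holonomy of a meridian. It is continuous in $\theta$, and equals $2\pi$ at $\theta=0$. So it is the same for all such cells. We compute it at a cell $F+iF$, where $F$ is a wall of a Weyl chamber. Going around this cell, the pair of chambers $(\re,\im)$ takes the values
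\[
(g,g),\quad (g,g\sigma_k),\quad (g\sigma_k,g\sigma_k),\quad (g\sigma_k,g\sigma_k^2).
\]
By \eqref{eq:normal}, the four dihedral angles are $\varphi$, $\pi-\omega-\varphi$, $\varphi$ and $\pi-\omega-\varphi$. Their sum is $2\pi-2\omega<2\pi$. In particular $T$ is nonnegatively curved.

Finally, the orthogonal projection of $\dev$ to $E_Z$ is invariant under the local holonomy. So it induces a $1$-Lipschitz map $T\to E_Z$, which is an isometry on the tangent space of the stratum. This tangent space is therefore isometrically embedded in $T$. By the splitting theorem for nonnegatively curved spaces, $T=E_Z\times N$. The factor $N$ is the normal cone of a top cell of the stratum, so it has the stated properties.
\end{proof}

\subsection{Short loops in $\Delta$}

\begin{prop}\label{prop:four}
Theorem~\ref{thm:mass} holds for $n\le4$.
\end{prop}

\begin{proof}
By Proposition~\ref{prop:Y}(1), $(X,q_m)$ is a convex subspace of $Y$ at $\theta=0$. This settles $n=3$. It also shows that for $n=4$ the cone $X$ is locally CAT$(0)$ away from the apex. Suppose that it is not CAT$(0)$, so that $\Delta$ contains an isometrically embedded circle of length $<2\pi$.

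A \emph{string} is a cyclic sequence $p=(p_j)$ of points of $\Delta$ in which consecutive points lie in a common simplex. It determines a broken geodesic loop, whose length for $q^\theta$ we denote by $L(\theta,p)$. Suppose that $L(\theta,p)<2\pi$, and cut the loop at $p_0$ and at the point halfway around. The cone over each half is a flat sector of angle $L/2<\pi$ mapped into $X$. The chords of the two sectors have length $2\sin(L/4)<2$, so they form a bigon in $Y$. We call $(\theta,p)$ \emph{essential} if this bigon is essential.

By Lemma~\ref{lem:bigon}(3), being essential is preserved by continuous deformations with $L<2\pi$. Constant strings are not essential. By Lemma~\ref{lem:bigon}(1), our circle gives an essential pair $(0,p^0)$. Choose simplices $\Sigma_j$ containing $p^0_{j-1}$ and $p^0_j$, and let $Q=\prod_j(\Sigma_j\cap\Sigma_{j+1})$. This is a compact family of strings.

\smallskip\noindent
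\underline{Claim: if $p$ is a local minimum of $L(\theta,\cdot)$ on $Q$, then $\partial_\theta L(\theta,p)\le0$.}
We may assume that $p$ is not constant, and we merge consecutive equal points. Let $\gamma$ be the loop, parametrized by arc length in the unit sphere of $q^\theta$. For $s\in[0,1]$, put $h_s=\phi_\gamma(s)\ge0$. By \eqref{eq:res},
\[
\partial_\theta L=\frac12\int\big[(\partial_\theta q^\theta)(\gamma',\gamma')-(\partial_\theta q^\theta)(\gamma,\gamma)\big]
=\theta\int_0^1\!\Big(\int (h_s')^2-h_s^2\Big)ds .
\]
On each segment $h_s''=-h_s$. So the inner integral equals
\[
-\sum_j\phi_{p_j}(s)\,\big(\phi_{w_j^+}(s)+\phi_{w_j^-}(s)\big),
\]
where $w_j^\pm$ are the unit tangent vectors at $p_j$ pointing towards $p_{j\pm1}$.

The point $p_j$ can move freely in the open simplex that contains it. By minimality, the components of $w_j^+$ and $w_j^-$ in the span of this simplex cancel. Their normal components are nonnegative combinations of the normal components of vertices. The latter are nonnegative functions, by \eqref{eq:proj}. Hence $\phi_{w_j^+}+\phi_{w_j^-}\ge0$, which proves the claim.

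\smallskip
Fix $\theta_1<\pi$. Choose $\lambda<2\pi$ and $\eta>0$ with $L(0,p^0)+\eta\pi<\lambda$. The essential pairs in $[0,\theta_1]\times Q$ with $L\le\lambda$ form a compact set. Let $(\theta,p)$ minimize $L-\eta\theta$ on this set. Then $L(\theta,p)<\lambda$, so $(\theta,p)$ is a local minimum of $L-\eta\theta$ on $[0,\theta_1]\times Q$. By the claim, $\theta=\theta_1$. Thus $Q$ contains an essential string for every $\theta_1<\pi$.

On the other hand, $\Delta$ is simply connected. So there is $N$ such that every string in $Q$ can be deformed to a constant one through strings with at most $N$ points. Indeed, first move within $Q$ to a fixed edge loop, and then contract that loop. As $\theta\to\pi$, we have
\[
\frac{G_\theta(s,s')^2}{G_\theta(s,s)\,G_\theta(s',s')}\longrightarrow1\qquad(0<s,s'<1),
\]
so the diameters of the simplices tend to $0$. For $\theta$ close to $\pi$, all strings with at most $N$ points therefore have length $<2\pi$. Then no string in $Q$ is essential, which is a contradiction.
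\end{proof}

\section{Braids on five or more strands}\label{sec:five}
Deleting the $n$-th particle and its strand defines a map $F\colon X_n\to X_{n-1}$, linear on chambers.

\begin{lem}\label{lem:forget}
Suppose that $X_{n-1}$ is CAT$(0)$ for some given masses. Let $\gamma_0,\gamma_1$ be piecewise linear paths in $X_n$ with the same endpoints. Then they are homotopic rel endpoints through paths of bounded length, whose images under $F$ are no longer than the longer of $F\gamma_0$ and $F\gamma_1$.
\end{lem}

\begin{proof}
A \emph{cluster} is a maximal set of particles with the same position. The stabilizer in $\PBr_n$ of a point of $X_n$ is the product of the pure braid groups of its clusters. It maps onto the stabilizer of the image point in $X_{n-1}$. Hence the kernel $K$ of $\PBr_n\to\PBr_{n-1}$ acts on each fiber $F^{-1}(\bar x)$, and the quotient is the line of positions of the $n$-th particle.

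By the Fadell--Neuwirth sequence, $K$ is the fundamental group of a plane with $n-1$ punctures. It is the free product of the subgroups generated by loops around the punctures in each cluster of $\bar x$. Lift the line by letting the $n$-th particle pass above all the others. These free factors are the stabilizers of the lifted points over the clusters, and all other points of the lift have trivial stabilizer. So the fiber is the Bass--Serre tree of this splitting, with rays attached. Over an open chamber of $X_{n-1}$, the combinatorial tree is constant and its edge lengths are linear in $\bar x$. Over the boundary of the chamber, the edges of length zero are collapsed.

Let $R\subset X_n$ be the union of the chambers indexed by $\Br_{n-1}\subset\Br_n$. Thus $R\cong X_{n-1}\times[0,\infty)$, where the last coordinate is the distance by which the $n$-th particle lies to the right of all the others. It meets each fiber in a ray. Let $\Phi_s$ move each point a distance $s$, inside its fiber, towards the end of this ray. By the description above, $(p,s)\mapsto\Phi_s(p)$ is piecewise linear on each chamber, and for large $s$ the paths $\Phi_s\gamma_0$ and $\Phi_s\gamma_1$ lie in $R$.

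Deform each $\gamma_j$ to $\Phi_s\gamma_j$, connecting the latter to the original endpoints along flow lines. This does not change the length of the image under $F$. Inside $R$, use the geodesic homotopy in the first factor and the linear homotopy in the second. Convexity of the metric of $X_{n-1}$ gives the required bound.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mass}]
We use induction on $n$. By Proposition~\ref{prop:four} we may assume that $n\ge5$. The tangent cone of $X_n$ along the ray of a vertex $v$ is $\R\times X_k\times X_{n-k}$, where the last two factors carry the masses of $J(v)$ and of its complement. So for all positive masses, $X_n$ is locally CAT$(0)$ away from the apex.

Suppose that $(X_n,q_m)$ is not CAT$(0)$. A short isometrically embedded circle gives points $x,y$ with $|x|=|y|=1$, joined by two distinct piecewise linear geodesics $\gamma_0,\gamma_1$ of length $\lambda<2$. By Lemma~\ref{lem:bigon}(1) they form an essential bigon.

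Parametrize both geodesics by $[0,1]$ with constant speed. Represent their images in $V$ by paths $(\gamma_{j,1},\dots,\gamma_{j,n})$ in $\R^n$ whose $m$-barycenter is $0$. Let $(x_i)$ and $(y_i)$ be the endpoints of these paths. For $a\in\R^n$, put
\[
E_j(a)=\sum_ia_i\int_0^1(\gamma_{j,i}')^2,
\]
so that $E_0(m)=E_1(m)=\lambda^2$. As $n\ge5$, the four linear equations
\[
\sum a_ix_i^2=0,\qquad \sum a_iy_i^2=0,\qquad \sum a_i(x_i+y_i)=0,\qquad E_0(a)=E_1(a)
\]
have a solution $a\ne0$. Choose its sign so that $E_0(a)\le0$. We may also assume that $a$ has a negative entry, for otherwise $E_0(a)=0$ and we can replace $a$ by $-a$. Let $m^*$ be the point where the ray $m+sa$, $s\ge0$, reaches the boundary of the positive orthant.

Let $m'$ lie on the segment $[m,m^*]$, and let $M=\sum m'_i$. Then $\sum m_i'x_i^2=\sum m'_iy_i^2=1$, so $M>0$. If $c$ is the $m'$-barycenter of $x$, then that of $y$ is $-c$. Hence, measuring with $q_{m'}$,
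\[
(|x|+|y|)^2=4-4Mc^2,\qquad
\operatorname{length}(\gamma_j)^2\le E_j(m')-4Mc^2\le\lambda^2-4Mc^2 .
\]
So both paths are $\epsilon$-short along the whole segment, for a fixed $\epsilon>0$. After decreasing $\epsilon$, this remains true when $m^*$ is slightly perturbed among nonnegative vectors. We may therefore assume that exactly one coordinate of $m^*$ vanishes, and after relabeling that it is the $n$-th. Then $q_{m^*}$ is the pullback under $F$ of a metric on $X_{n-1}$, which is CAT$(0)$ by induction.

Lemma~\ref{lem:forget} gives a homotopy from $\gamma_0$ to $\gamma_1$ through paths that have bounded $q_m$-length and are $\epsilon$-short for $q_{m^*}$. Put $m^\eta=(1-\eta)m^*+\eta m$. Taking $c$ to be the $m^*$-barycenter in the definition of $q_{m^\eta}$, we see that $q_{m^\eta}\le q_{m^*}+C\eta\,q_m$ for some constant $C$. Also, $|x|$ and $|y|$ depend continuously on $\eta$. So for small $\eta>0$, all the paths of the homotopy are $\epsilon/2$-short for $q_{m^\eta}$, and the bigon $(\gamma_0,\gamma_1)$ is trivial for this metric. By Lemma~\ref{lem:bigon}(3), applied along $[m,m^\eta]$, it is trivial for $q_m$. This is a contradiction.
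\end{proof}

\section{Ending remarks}\label{sec:end}
Theorem~\ref{thm:A} settles the conjectures of \cite[Section 7]{Hua}. The Charney--Davis conjecture in type $D_n$, for $n\ge4$, is not settled here. The argument of Section~\ref{sec:five} does not apply to it, because the mirrors $x_i=x_j$ and $x_i=-x_j$ are orthogonal only when $m_i=m_j$.

The deformation of Section~\ref{sec:four} has an analogue for every finite Coxeter group \cite{CHL}. To use it in rank four or more, one would need an analogue of Theorem~\ref{thm:PP} for the complexified links, along the whole deformation. A natural route is to extend the Claim in the proof of Proposition~\ref{prop:four} from loops in the real complex to all closed geodesics in the unit sphere of $Y$. We have not been able to prove such an extension.

\end{document}
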